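# The Cheng–Yau conjecture in dimension two, and for domains of finite type in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $n\ge2$ and "smooth" means $C^\infty$. The **Cheng–Yau conjecture** asserts that a smoothly bounded pseudoconvex domain in $\mathbb C^n$ whose Bergman metric is Einstein is biholomorphic to the ball. The best previous results are the following.

- It holds for strongly pseudoconvex domains, by Fu–Wong [FW] and Nemirovski–Shafikov [NS] for $n=2$, and by Huang–Xiao [HX] in general.
- Savale–Xiao [SX] proved it for domains of finite type in $\mathbb C^2$.
- Hsiao–Huang–Li [HHL] proved it for real-analytic boundaries. They also excluded weakly pseudoconvex $h$-extendible boundary points, which covers convex domains of finite type.
- Yuan [Yu] proved it for Reinhardt domains. Exponentially flat boundary points are studied in [Ex].

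We remove the finite type hypothesis in dimension two. In all dimensions, we remove real-analyticity and $h$-extendibility for domains of finite type.

**Theorem A.** *A smoothly bounded pseudoconvex domain in $\mathbb C^2$ has Einstein Bergman metric if and only if it is biholomorphic to the ball.*

**Theorem B.** *Let $\Omega\subset\mathbb C^n$ be a pseudoconvex domain, possibly unbounded, whose Bergman metric is Einstein where it is defined. Then every smooth boundary point of finite D'Angelo type is strongly pseudoconvex. In particular, the Cheng–Yau conjecture holds for smoothly bounded pseudoconvex domains of finite type in every dimension.*

For smoothly bounded pseudoconvex domains, the Bergman metric is Einstein as soon as it is extremal or has constant scalar curvature [EG] (see also [LL]). Both characterizations of the ball therefore hold under these weaker hypotheses. We do not settle the conjecture for domains with infinite type points when $n\ge3$.

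**Method.** Huang and Li [HL], who consider only strongly pseudoconvex boundaries, localize the Bergman kernel and turn the Einstein condition into an exact solution of Fefferman's equation. This forces the boundary to be spherical, and the argument is local. We use Fefferman's defining function to write sphericity as a system of identities whose only denominator is the Levi determinant. These identities still carry information where the Levi form degenerates. They produce an explicit scaling limit that violates the Einstein condition.

### Quoted results

Write $K_\Omega$ for the Bergman kernel on the diagonal, and put
$$c_n=\frac{(n+1)^n\pi^n}{n!},\qquad J(u)=-\det\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix}.$$
Say that $\Omega$ *satisfies* (E) if
$$\det(\partial_j\partial_{\bar k}\log K_\Omega)=c_nK_\Omega\quad\text{wherever }K_\Omega>0.\tag{E}$$
The ratio $\mathcal B_\Omega=\det(\partial_j\partial_{\bar k}\log K_\Omega)/K_\Omega$ is a biholomorphic invariant.

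**(Q1)** Suppose a pseudoconvex domain, possibly unbounded, has Einstein Bergman metric and a smooth strongly pseudoconvex boundary point. Then it satisfies (E), and its boundary is locally CR diffeomorphic to the sphere near every such point. This is the argument of [HL], in the form proved in [HHL]; see also [Yu, §2].

**(Q2)** The conjecture holds for smoothly bounded strongly pseudoconvex domains [FW, NS, HX].

**(Q3)** At a point of finite D'Angelo type of a smooth pseudoconvex boundary, the Levi determinant vanishes to at most finite order [Ni].

**(Q4)** Let $v<0$ be smooth and plurisubharmonic on a pseudoconvex domain. Let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form with $i\bar\alpha\wedge\alpha\le H\,i\partial\bar\partial(-\log(-v))$. Then $\bar\partial u=\alpha$ has a solution with $\int|u|^2\le C\int H$, where $C$ is absolute [DF, Bł].

**(Q5)** Near a strongly pseudoconvex point of $\{\rho=0\}$, a smooth defining function $u$ with $J(u)=1+O(\rho^{n+1})$ is unique modulo $O(\rho^{n+2})$. One is obtained from $\rho J(\rho)^{-1/(n+1)}$ by finitely many steps $u\mapsto u\,(1+c(1-J(u)))$, with constants $c$ [Fe].

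## 2. Forbidden scaling limits

Write $Z=(z,w)=(z_1,z',w)\in\mathbb C\times\mathbb C^{n-2}\times\mathbb C$. For an entire function $f$ of one variable, put
$$\varrho_f=\operatorname{Re}w+|f(z_1)|^2+|z'|^2,\qquad X_f^\varepsilon=\{\varrho_f<\varepsilon\},\qquad X_f=X_f^0 .$$
Call $X_f$ a *limit of* $\Omega$ if, for every ball $U$ and every $\varepsilon>0$, there is an injective holomorphic map $\Psi:U\to\mathbb C^n$ with
$$U\cap X_f^{-\varepsilon}\subset\Psi^{-1}(\Omega)\subset X_f^{\varepsilon}.$$

**Lemma 2.1.** *Let $f$ be a nonconstant polynomial or $\exp$. If a pseudoconvex domain $\Omega$ satisfies* (E) *and $X=X_f$ is a limit of $\Omega$, then $X$ satisfies* (E).

*Proof.* Put $h=(2-w)^{-1}$ in the polynomial case, and $h=(2-w)^{-1}(2-w-z_1)^{-1}$ in the exponential case. On $X^1$ each factor of the denominator has real part greater than $1$, and $|Z|\le C/|h|$. Thus $0<|h|<1$ and $h\to0$ at infinity. Also $h^{n+1}\in L^2(X)$, so $K_X>0$.

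Choose maps $\Psi_j$ for balls $U_j\uparrow\mathbb C^n$ and $\varepsilon_j\downarrow0$, and let $K_j=(K_\Omega\circ\Psi_j)|\det\Psi_j'|^2$. For any domain $X'\Subset X$ we have $K_j\le K_{X'}$ for large $j$. So the $K_j$ are locally bounded and $\limsup K_j\le K_X$.

For the opposite inequality, fix a nonzero $\varphi\in A^2(X)$, $\varepsilon\in(0,1)$ and $A>0$. Set $\varphi_\varepsilon(z,w)=\varphi(z,w-\varepsilon)\in A^2(X^\varepsilon)$. Take a smooth convex nondecreasing function $\kappa$, constant on $(-\infty,-4A]$, with $\kappa(t)=t$ for $t\ge-2A$. For large $j$, the function $v=\kappa(\log|h|)\circ\Psi_j^{-1}$ extends by a constant to a smooth negative plurisubharmonic function on $\Omega$.

Fix a cutoff $0\le\chi\le1$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Extend
$$\tilde\varphi=\chi(v/A)\,(\varphi_\varepsilon\circ\Psi_j^{-1})\det(\Psi_j^{-1})'$$
by zero to $\Omega$. Since $i\partial\bar\partial(-\log(-v))\ge v^{-2}\,i\partial v\wedge\bar\partial v$, (Q4) gives $u$ with $\bar\partial u=\bar\partial\tilde\varphi$ and
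$$\|u\|^2\le C\int_{X^\varepsilon\cap\{|h|\le e^{-A}\}}|\varphi_\varepsilon|^2=:\eta_A^2 .$$
Here $\eta_A\to0$ as $A\to\infty$.

Fix $Z\in X$. For large $A$, the function $(u\circ\Psi_j)\det\Psi_j'$ is holomorphic on a fixed ball about $Z$, so its modulus at $Z$ is at most $C_Z\eta_A$. Testing with $\tilde\varphi-u\in A^2(\Omega)$ gives
$$\liminf_j K_j(Z)^{1/2}\ge\frac{|\varphi_\varepsilon(Z)|-C_Z\eta_A}{\|\varphi\|+\eta_A}.$$
Let $A\to\infty$, then $\varepsilon\to0$. We obtain $K_j\to K_X$ pointwise. By Montel's theorem for the polarized kernels, all derivatives converge locally uniformly. So (E) passes to the limit. ∎

**Proposition 2.2.** *If $\Omega$ is pseudoconvex and satisfies* (E)*, and $f$ is $\exp$ or a polynomial of degree $m\ge2$, then $X_f$ is not a limit of $\Omega$.*

*Proof.* By Lemma 2.1 it suffices to show that $X_f$ fails (E).

For $f=z_1^m$, a Cayley transform identifies $X_f$ with $\{|z_1|^{2m}+|z'|^2+|w|^2<1\}$. We use a moment inequality, as in [Yu]. Rescale the coordinates so that each $\int|Z_j|^2$ equals the volume $V$. Then $\mathcal B(0)=V$. The centered ball of volume $V$, of radius $R$ say, has strictly smaller second moment, so $nR^2V/(n+1)<nV$. Hence $V=\pi^nR^{2n}/n!<c_n$.

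For a general polynomial of degree $m$, the dilations $(ctz_1,t^mz',t^{2m}w)$, with suitable $c$ and $t\to\infty$, show that $X_{z_1^m}$ is a limit of $X_f$. Apply Lemma 2.1 again.

For $f=\exp$, a Cayley transform followed by a dilation in $\zeta$ identifies $X_f$, for each $t>0$, with
$$\{(\zeta,y)\in\mathbb C\times\mathbb B^{n-1}:\operatorname{Re}\zeta<t\log(1-|y|^2)\}.$$
As $t\downarrow0$ these domains increase to the product of a half-plane and $\mathbb B^{n-1}$, so their kernels converge to its kernel. The product has $\mathcal B=2\pi c_{n-1}$, whereas $c_n/c_{n-1}=\pi(1+1/n)^n>2\pi$. ∎

## 3. Sphericity with controlled denominators

Let $M=\{\rho=0\}$ be a smooth pseudoconvex piece of $\partial\Omega$, with $\Omega=\{\rho<0\}$ locally and $\rho_w\neq0$. Put $\lambda=J(\rho)|_M\ge0$. This is the Levi determinant, and $S=\{\lambda>0\}$ is the strongly pseudoconvex set. Assume that $S$ is spherical.

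Near a point of $S$, a CR diffeomorphism $F$ into the sphere extends holomorphically to the side of $\Omega$, smoothly up to $M$, with $\det F'\ne0$. Define the row vector
$$\sigma=(\det F')^{-1/(n+1)}(1,F).$$
Let $\Sigma$ be the matrix with rows $\sigma,\partial_1\sigma,\dots,\partial_n\sigma$, so that $\det\Sigma=1$. Put $I_{1,n}=\operatorname{diag}(-1,1,\dots,1)$.

The function $R=\sigma I_{1,n}\sigma^*$ is a defining function whose bordered Hessian is $\mathcal H=\Sigma I_{1,n}\Sigma^*$. Hence $J(R)=1$. By (Q5), and because $n+2\ge4$, the derivatives of $R$ of order at most $3$ along $S$ are independent of $F$ and belong to $\lambda^{-1/(n+1)}C^\infty(M)[1/\lambda]$. Consequently
$$\Phi=\lambda^{1/(n+1)}\mathcal H,\qquad \omega_j=(\partial_j\Sigma)\Sigma^{-1}=(\partial_j\mathcal H)\mathcal H^{-1}$$
are well defined on all of $S$, **with entries in $C^\infty(M)[1/\lambda]$**.

Put $\omega=\sum\omega_jdZ_j$. On $S$ we have
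$$\omega_j\text{ is CR},\qquad d\omega=\omega\wedge\omega,\qquad\text{the top row of }\omega\text{ is }(0,dZ_1,\dots,dZ_n),\tag{3.1}$$
$$\Phi=\Phi^*,\quad\det\Phi=-\lambda,\quad\Phi_{00}=0,\quad d\Phi=\omega\Phi+\Phi\omega^*+\frac{d\lambda}{(n+1)\lambda}\Phi .\tag{3.2}$$
Since $\partial_j\Sigma=\omega_j\Sigma$ and $R=0$ on $S$, we also have
$$R_{jk}=\sum_{l=1}^n(\omega_j)_{kl}R_l\quad\text{on }S.\tag{3.3}$$

## 4. Points of finite type

In this section $0\in M$ has finite D'Angelo type and $S$ is spherical. Let $\hat\rho$ be the Taylor series of $\rho$ at $0$.

### 4.1. A formal map into the sphere

The next proposition replaces the extension theorem of Mir–Zaitsev [MZ], which is used in [HHL] and requires real-analyticity. Step 1 adapts the method of Segre sets [BER]. Step 3 is a formal counterpart of the pole-removal theorems of [CS, Ch].

**Proposition 4.1.** *There is a finite formal holomorphic map $F=(f,W):(\mathbb C^n,0)\to(\mathbb C^{n-1}\times\mathbb C,0)$ such that*
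$$\hat\rho=u\cdot(\operatorname{Re}W+|f|^2),$$
*where $u$ is a real formal series with $u(0)>0$.*

*Proof.* Replace $\bar Z$ by an independent variable $\zeta=(\chi,\tau)$. The ring of Taylor series of functions on $M$ is
$$\mathcal O=\mathbb C[[Z,\zeta]]/(\hat\rho)\cong\mathbb C[[Z,\chi]]\cong\mathbb C[[z,\zeta]].$$
By (Q3), $\lambda\neq0$ in $\mathcal O$. An identity on $S$ between elements of $C^\infty(M)[1/\lambda]$ holds on all of $M$ after multiplication by a high power of $\lambda$. So (3.1) and (3.2) hold over the fraction field of $\mathcal O$.

We use the following fact, valid over any field $k$ of characteristic zero.

$(*)$ *An element of $\operatorname{Frac}k[[Z,\chi]]$ killed by all $\partial/\partial\chi_i$ lies in $\operatorname{Frac}k[[Z]]$.*

Indeed, if the element is $c=a/b$, then $\partial_\chi^\alpha a=c\,\partial_\chi^\alpha b$ for all $\alpha$. So the Taylor coefficients in $\chi$ satisfy $a_\alpha b_\beta=a_\beta b_\alpha$, and $c=a_\beta/b_\beta$ whenever $b_\beta\ne0$.

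In particular, $\omega$ has coefficients in $\operatorname{Frac}\mathbb C[[Z]]$, and $\omega^*$ has coefficients in $\operatorname{Frac}\mathbb C[[\zeta]]$.

**Step 1: there is $Y\in GL_{n+1}(\operatorname{Frac}\mathbb C[[Z]])$ with $dY=\omega Y+\alpha Y$ for some scalar $1$-form $\alpha$.**

Write $\hat\rho=0$ as $w=\Theta(z,\zeta)$. Let $s,t$ be $(n-1)$-tuples of indeterminates, and set
$$b=(t,\bar\Theta(t,0)),\qquad a=(s,\Theta(s,b)),\qquad k=\operatorname{Frac}\mathbb C[[s,t]].$$
Then $\hat\rho(0,b)=\hat\rho(a,b)=0$.

The series $\Theta(s,b)$ depends on $t$. Otherwise $a=(s,\Theta(s,0))$ would parametrize a formal complex hypersurface in $M$, contradicting finite type. So $(s,t)\mapsto a$ has generic rank $n$, and therefore
$$\varphi(a)\neq0\quad\text{for every nonzero }\varphi\in\mathbb C[[Z]].\tag{4.1}$$

For $a'\in\{a,0\}$, expansion about $(a',b)$ embeds $\mathcal O$ in
$$k[[Z,\zeta]]/(\hat\rho(a'+Z,b+\zeta))\cong k[[Z,\chi]]\cong k[[z,\zeta]].$$
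Injectivity follows by setting $s=t=0$. The identities (3.1) and (3.2) persist in these rings' fraction fields.

By (4.1), $\omega(a+Z)$ has entries in $k[[Z]]$. The formal Frobenius theorem gives $Y_1\in GL_{n+1}(k[[Z]])$ with $dY_1=\omega(a+Z)Y_1$.

Working at $(a,b)$, let $U$ be $Y_1^{-1}\Phi$ divided by one of its nonzero entries. By (3.2),
$$dU=U\omega^*(b+\zeta)+\alpha_1U$$
for a scalar form $\alpha_1$. The entry of $U$ that equals $1$ shows that $\alpha_1$ is a combination of the $d\zeta_j$. By $(*)$, with the roles of the variables exchanged, $U$ has entries in $\operatorname{Frac}k[[\zeta]]$.

Now work at $(0,b)$, and let $Y$ be $\Phi U^{-1}$ divided by one of its nonzero entries. The same argument gives $dY=\omega(Z)Y+\alpha Y$, with $Y$ and $\alpha$ defined over $\operatorname{Frac}k[[Z]]$.

Finally, let $k_0\subset\mathbb C$ be a countable field over which $\omega$ is defined. The coefficients of numerators and denominators for $Y$ and $\alpha$ generate a countable extension of $k_0$. Embed this extension in $\mathbb C$ over $k_0$. This proves Step 1.

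**Step 2: a multiple of $\hat\rho$ of finite rank.**

Multiply $Y$ by a scalar so that its top row $v$ has coprime entries in $\mathbb C[[Z]]$. By (3.1), its other rows are $\partial_jv-\alpha_jv$. Hence
$$\mathcal W:=\det(v,\partial_1v,\dots,\partial_nv)\ne0.$$
The Hermitian matrix $E=Y^{-1}\Phi(Y^*)^{-1}$ satisfies $dE=(\text{scalar form})E$. Dividing it by a nonzero value $xEx^*$, with $x\in\mathbb C^{n+1}$, gives a constant invertible Hermitian matrix $C$. Since $\Phi_{00}=0$,
$$H:=vCv^*=A\hat\rho$$
for a real formal series $A$. Applying $J$ gives
$$A^{n+1}\lambda=-\det C\cdot\mathcal W(Z)\overline{\mathcal W}(\zeta)\quad\text{in }\mathcal O.\tag{4.2}$$

**Step 3: $A$ is a unit.**

Otherwise, let $\pi$ be a prime factor of $A$ in the factorial ring $\mathcal O$. By (4.2), after conjugating $\pi$ if necessary, $\pi$ divides $\mathcal W(Z)$. Primes of $\mathbb C[[Z]]$ remain prime in $\mathbb C[[Z,\chi]]$, so we may take $\pi\in\mathbb C[[Z]]$.

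In $\mathcal O/(\pi)$, the series $H$ and all $\partial H/\partial\zeta_j$ vanish. That is,
$$vC\,(v^*,\partial_{\zeta_1}v^*,\dots,\partial_{\zeta_n}v^*)=0.$$
Since $v\not\equiv0 \pmod\pi$, it follows that $\pi$ divides $\overline{\mathcal W}(\zeta)$. Hence $\pi(Z)=\text{unit}\cdot\pi'(\zeta)$ in $\mathcal O$ for some $\pi'\in\mathbb C[[\zeta]]$.

Substituting $(0,b)$ gives $\pi'(b)=0$. Substituting $(a,b)$ then gives $\pi(a)=0$, contradicting (4.1).

**Step 4: normal form.**

Replacing $C$ by $-C$ if necessary, assume $A(0)>0$. Since $H(0)=0$ and $dH(0)\ne0$, the vector $v(0)$ is nonzero and null. In a suitable basis, $v(0)=(1,0,\dots,0)$ and
$$H=\operatorname{Re}(v_n\bar v_0)+\sum_{j=1}^{n-1}\epsilon_j|v_j|^2,\qquad\epsilon_j=\pm1.$$
Put $f_j=v_j/v_0$, $W=v_n/v_0$ and $u=|v_0|^2/A$.

Let $\mathcal L$ be the Levi matrix in a frame $L_1,\dots,L_{n-1}$ of $T^{1,0}M$, and let $N=(L_if_j)$. Then $\mathcal L=uN\operatorname{diag}(\epsilon_j)N^*$ in $\mathcal O$. So $\det N\neq0$ and
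$$(\operatorname{adj}N)\,\mathcal L\,(\operatorname{adj}N)^*=u|\det N|^2\operatorname{diag}(\epsilon_j).$$
By Borel's lemma and pseudoconvexity, the diagonal entries on the left are Taylor series of nonnegative functions. Hence every $\epsilon_j=1$.

If $F=(f,W)$ were not finite, it would vanish on a nonconstant formal curve. So would $\hat\rho$, contradicting finite type. ∎

### 4.2. Scaling at a formal branch point

For real-analytic $M$, [HHL] work at a generic branch point of $F$ lying on $M$. Our map $F$ may diverge, so we use a formal arc of such points.

**Proposition 4.2.** *If $\lambda(0)=0$, then $X_{z_1^m}$ is a limit of $\Omega$ for some $m\ge2$.*

*Proof.* Since $dW(0)\neq0$, we can choose formal source coordinates $x$ with $x_n=W$. Use coordinates $(y,w)$ on the target. In $\mathcal O$, $\lambda$ is a unit times $|\det F'|^2$. So $\det F'$ is a nonzero nonunit. Let $q$ be one of its prime factors, and let $D=\{q=0\}$.

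Since $F$ is finite, the contraction of $(q)$ to $\mathbb C[[y,w]]$ is a principal prime ideal $(\varphi)$. Put $\Delta=\{\varphi=0\}$, and write $\varphi\circ F=q^mq_1$ with $q\nmid q_1$. At the generic point of $D$,
$$dq\ne0,\qquad(d\varphi)\circ F\ne0,\qquad q_1\ne0,\qquad F|_D\text{ is an immersion}.\tag{4.3}$$
The last assertion holds because $D\to\Delta$ induces a finite separable extension of fraction fields.

If $m=1$, then $dq$ would lie in the span of the $dF_j$ at the generic point of $D$. Then $F'$ would be invertible there, which it is not. So $m\ge2$. Differentiating $\varphi\circ F$ in $x_n$ now gives
$$\varphi_w\circ F\equiv-\sum_j(\varphi_{y_j}\circ F)\,\frac{\partial f_j}{\partial x_n}\pmod q.\tag{4.4}$$

**Step 1: there is a formal curve $\gamma(\tau)$ in $D$ through $0$, satisfying (4.3) over $\mathbb C((\tau))$, with $W(\gamma)=\tau^l$ and $f(\gamma)=O(\tau^l)$ for some $l\ge 1$.**

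Choose linear target coordinates $(\xi,s)\in\mathbb C^{n-1}\times\mathbb C$ in which $\varphi$ is regular in $s$ of order $\operatorname{ord}\varphi$. The integral domain $\mathbb C[[x]]/(q)$ is finite over $\mathbb C[[\xi]]$, so each of its nonzero elements divides a nonzero element of $\mathbb C[[\xi]]$. Hence there is a nonzero $r\in\mathbb C[[\xi]]$ such that (4.3) holds along every formal curve in $D$ on which $r\ne0$.

Let $k_0\subset\mathbb C$ be a countable field containing the coefficients of $\varphi$, of $r$, and of the linear coordinate change. Choose $\nu\in\mathbb C^{n-1}$ with entries algebraically independent over $k_0$. Then $r(\tau\nu)\ne0$.

By the Weierstrass and Newton–Puiseux theorems, $\varphi(\tau\nu,s)=0$ has a Puiseux root $s(\tau)$ of order at least $1$, with coefficients in the algebraic closure of $k_0(\nu)$. Write
$$\eta(\tau)=(\tau\nu,s(\tau))=\tau\eta_1+\text{higher order terms}.$$
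By finiteness, $\eta=F\circ\gamma$ for a Puiseux curve $\gamma$ in $D$ through $0$. It satisfies (4.3).

Suppose that the $w$-component of $\eta_1$ is zero. The derivations $\partial/\partial\nu_i$ of $k_0(\nu)$ extend to its algebraic closure, and they act on series coefficientwise. Applying them to $\varphi(\eta)=0$ shows that the nonzero covector $d\varphi(\eta)$ annihilates the vectors $\tau^{-1}\partial\eta/\partial\nu_i$. At $\tau=0$ these vectors form a basis of $\{w=0\}$. So the lowest order term of $d\varphi(\eta)$ is a multiple of $dw$. This contradicts (4.4).

Thus the $w$-component of $\eta_1$ is nonzero. Reparametrizing $\gamma$ proves Step 1.

**Step 2: normal form along an arc in $M$.**

Put $\varrho_0=\operatorname{Re}w+|y|^2$, and substitute $\tau=te^{i\vartheta}$ with $t,\vartheta$ real. After division by $t^l$, the equation $\varrho_0(F(\gamma(\tau)))=0$ reads $\cos l\vartheta+O(t)=0$. It has a solution $\vartheta(t)\in\frac\pi{2l}+t\mathbb R[[t]]$. Let $x(t)=\gamma(te^{i\vartheta(t)})$. At $F(x(t))$,
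$$\partial\varrho_0\big((F\circ\gamma)'\big)=\tfrac l2\tau^{l-1}+O(t^{2l-1})\ne0.\tag{4.5}$$

Let $\mathbb K$ be the field of complex Puiseux series in $t$, with conjugation acting on coefficients. It is algebraically closed, and its real subfield is real closed. Regard all our series as formal germs over $\mathbb K$ at $x(t)$ and at $F(x(t))$.

A Heisenberg translation preserving $\varrho_0$ moves $F(x(t))$ to $0$. By (4.5), the tangent plane of $\Delta$ is then different from $\{w=0\}$. After a unitary change of $y=(y_1,y')$ over $\mathbb K$,
$$\Delta=\{y_1=G(y',w)\},\qquad G=cw+(\text{terms of degree}\ge2).$$
By (4.3), $(y_1-G)\circ F=z_1^m$, where $z_1$ is a unit times $q$. Again by (4.3), the functions $z_1$, $z'=y'\circ F$ and $w\circ F$ form a coordinate system at $x(t)$.

Let $\Xi$ be the inverse chart, with values in the original coordinates $Z$. Then $\Xi(0)\in(t\mathbb C[[t]])^n$, the matrix $\Xi'(0)$ is invertible over $\mathbb K$, and
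$$\hat\rho\circ\Xi=u_t\cdot\big(\operatorname{Re}w+|z_1^m+G(z',w)|^2+|z'|^2\big),\qquad u_t(0)=u(0)+O(t).\tag{4.6}$$
Give $z_1,z',w$ the weights $1,m,2m$. The lowest weight part of (4.6) is $u_t(0)\varrho_{z_1^m}$, of weight $2m$.

**Step 3: truncation.**

Choose $B\ge1$ so that the entries of $\Xi'(0)^{-1}$, and the coefficients of degree at most $2m$ in $\Xi$ and in (4.6), are all $O(t^{-B})$. Fix $A>(2m+1)B$.

Truncate $\Xi$ at degree $2m$, and truncate each remaining coefficient at a sufficiently high order in $t$. For small $t>0$ this gives an actual polynomial map $\Xi_t$. The Taylor coefficients of $\rho\circ\Xi_t$ at $0$ of degree at most $2m$ agree with those of (4.6) modulo $O(t^{2mA+1})$.

On a ball of radius $c't^{2B}$, with $c'>0$ small and fixed, $\Xi_t$ is injective. On the same ball, the derivatives of $\rho\circ\Xi_t$ of order $2m+1$ are $O(t^{-(2m+1)B})$.

Set $\Psi_t(z_1,z',w)=\Xi_t(t^Az_1,t^{mA}z',t^{2mA}w)$. On any fixed ball, $\Psi_t$ is injective for small $t$, and Taylor's formula gives
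$$t^{-2mA}\rho\circ\Psi_t=u(0)\varrho_{z_1^m}+O(t)+O(t^{A-(2m+1)B}).$$
So $X_{z_1^m}$ is a limit of $\Omega$. ∎

**Proof of Theorem B.** By (Q3), there are strongly pseudoconvex points near any smooth boundary point of finite type. By (Q1), $\Omega$ satisfies (E) and $S$ is spherical. Propositions 4.2 and 2.2 show that $\lambda\neq0$ at the given point. The last assertion follows from (Q2). ∎

## 5. Dimension two

Let $n=2$, and let $M$ be as in §3. Assume that $\Omega$ is pseudoconvex and satisfies (E), and that $S$ is spherical. Put
$$p=-\frac{\rho_z}{\rho_w},\qquad \mathsf e=\frac{\rho_w}{\rho_{\bar w}},\qquad L=\partial_z+p\,\partial_w,\qquad T=\partial_w-\mathsf e\,\partial_{\bar w},$$
and let $g=\bar Lp$ and $\beta=Tp$.

On $M$, the frame $L,\bar L,T$ is dual to $dz,\ d\bar z,\ \theta=dw-p\,dz$. The Levi form is $\mu=-\rho_wg\ge0$, so $S=\{\mu>0\}$. Applying commutators to $z,\bar z,w$ gives
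$$[\bar L,L]=gT,\qquad[T,L]=\beta T,\qquad[T,\bar L]=0,\qquad\bar L\beta=Tg.\tag{5.1}$$
We have $|\mathsf e|=1$ and $\bar T=-\bar{\mathsf e}T$. The reality of $\mu$ and the identity $[\bar T,L]=0$ give
$$\bar g=\mathsf eg,\qquad L\bar{\mathsf e}=\beta\bar{\mathsf e},\qquad\bar L\bar{\mathsf e}=-\bar\beta\bar{\mathsf e}.\tag{5.2}$$

Apply $L$ to the identity $R_z+pR_w=0$ and use (3.3). This shows that on $S$ the function $Lp$ is a polynomial of degree at most three in $p$ with CR coefficients, the classical Tresse–Cartan condition. Hence the functions $Q_k=(g^{-1}\bar L)^kLp$ satisfy
$$Q_1=\frac{Lg}g+\beta,\qquad\bar LQ_1=gQ_2,\qquad\bar LQ_2=gQ_3,\qquad\bar LQ_3=0.\tag{5.3}$$

Put $X_1=L+\bar L$ and $X_2=i(L-\bar L)$. A piecewise smooth path is *horizontal* if it is tangent to their span. Its length means the length of its projection to the $z$-plane.

**Proposition 5.1.** *No horizontal path in $M$ joins $S$ to $M\setminus S$.*

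The proof occupies §§5.1–5.4.

### 5.1. Scaling

Let $x_j=(z_j,w_j)\in S$ stay in a compact subset of $M$, and let $r_j\to0$ be positive. Let $s_j(\zeta)$ be the endpoint of the horizontal lift, starting at $x_j$, of the segment $[z_j,z_j+r_j\zeta]$. Put
$$\delta_j=g(x_j)r_j^2,\qquad g_j=\frac{g\circ s_j}{g(x_j)}.$$
Since $\rho_w\circ s_j/\rho_w(x_j)\to1$, any limit of the $g_j$ is real and nonnegative.

**Lemma 5.2.** *Suppose that the $g_j$ are locally uniformly bounded on $\mathbb C$.*

*(i) Locally uniformly in $\zeta$, with constants independent of the smooth function $\varphi$,*
$$\partial_\zeta(\varphi\circ s_j)=(r_jL\varphi)\circ s_j+O(|\delta_jT\varphi|\circ s_j).$$
*The same holds with $\partial_{\bar\zeta}$ and $\bar L$.*

*(ii) If $g_j\to|f'|^2$ locally uniformly, with $f$ entire, then $X_f$ is a limit of $\Omega$.*

*Proof.* We have $d\theta=g\,dz\wedge d\bar z+\beta\,dz\wedge\theta$. So the form $\theta_j=s_j^*\theta/\delta_j=b_j'\,d\zeta+b_j\,d\bar\zeta$ satisfies
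$$d\theta_j=g_j\,d\zeta\wedge d\bar\zeta+r_j(\beta\circ s_j)\,d\zeta\wedge\theta_j.\tag{5.4}$$
It vanishes on radial vectors. In polar coordinates $\zeta=te^{i\vartheta}$ it therefore equals $A\,d\vartheta$, with $A|_{t=0}=0$ and $\partial_tA=O(t)+O(r_j)A$. Thus $A=O(t^2)$, and $b_j,b_j'$ are locally bounded. Since $(s_j)_*\partial_\zeta=r_jL+\delta_jb_j'T$, and similarly for $\partial_{\bar\zeta}$, this proves (i).

For (ii), fix a disc, and let $v_j$ be the Cauchy transform of $b_j$ over a larger disc. Then $\partial_{\bar\zeta}v_j=b_j$, and a subsequence of the $v_j$ converges uniformly to some $v$. Since $\partial_{\bar\zeta}(w\circ s_j)=\delta_jb_j$, the function $a_j=w\circ s_j-\delta_jv_j$ is holomorphic.

The form $\rho_w\theta=\partial\rho$ is imaginary on $M$, and $\rho_w(x_j)\delta_j=-\mu(x_j)r_j^2$ is real. So $b_j'=-\bar b_j+o(1)$. Passing to the limit in (5.4) gives $(2\operatorname{Re}v)_{\zeta\bar\zeta}=|f'|^2$ as distributions. Hence $2\operatorname{Re}v=|f|^2+2\operatorname{Re}h$ with $h$ holomorphic.

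The maps
$$\Psi_j(\zeta,w)=\big(z_j+r_j\zeta,\ a_j(\zeta)+\delta_j(h(\zeta)-w/2)\big)$$
are holomorphic and injective. They differ from $s_j(\zeta)\in M$ by $(0,\delta_j(h-w/2-v_j))$. By Taylor's formula,
$$\frac{\rho\circ\Psi_j}{\mu(x_j)r_j^2}\longrightarrow\operatorname{Re}w+|f(\zeta)|^2,$$
uniformly for $\zeta$ in the disc and $w$ bounded. ∎

### 5.2. The Levi form varies slowly in horizontal directions

**Lemma 5.3.** *On each compact subset of $M$, $|Lg|\le C_\varepsilon\mu^{1-\varepsilon}$ for every $\varepsilon\in(0,1)$.*

*Proof.* Where $\mu=0$ we have $d\mu=0$, so $Lg=0$. If the lemma fails, there are therefore $\varepsilon>0$ and $x_j\in S$ with $\mu(x_j)\to0$ and $|Lg(x_j)|\ge\mu(x_j)^{1-\varepsilon}$.

Fix an integer $k>1/\varepsilon$, and write $L^I$ for words in $L,\bar L$. Let $r_j$ be the largest number such that
$$r_j^{|I|}|L^Ig(x_j)|\le|g(x_j)|\qquad(1\le|I|\le k).$$
Then $r_j=O(\mu(x_j)^\varepsilon)$. Put $g_{j,I}=(r_j^{|I|}L^Ig)\circ s_j/g(x_j)$.

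For $|I|>k$ these functions tend to $0$ locally uniformly. Integration along rays and downward induction on $|I|$ show that all the $g_{j,I}$ are locally bounded. By Lemma 5.2(i), applying $\partial_\zeta$ or $\partial_{\bar\zeta}$ to $g_{j,I}$ prepends $L$ or $\bar L$ to $I$, with error $O(r_j^2)$.

Along a subsequence, then, $g_{j,I}\to\partial^IG$ for all $I$, where $G$ is a real polynomial in $\zeta,\bar\zeta$ with $G(0)=1$. The maximality of $r_j$ makes $G$ nonconstant.

Near $0$, the rescaled equations (5.3) converge to $(G^{-1}\partial_{\bar\zeta})^3(G_\zeta/G)=0$. If $P$ is a polynomial with $P_{\bar\zeta}=G$, this means
$$G_\zeta=G\cdot(A_0+A_1P+A_2P^2)$$
with the $A_i$ holomorphic near $0$.

Treat $\bar\zeta$ as an independent variable and compare degrees in it. The last factor must be independent of $\bar\zeta$. Hence $(\log G)_{\zeta\bar\zeta}=0$ near $0$, and so $G(\zeta,\bar\zeta)=|G(\zeta,0)|^2$. Thus $G=|f'|^2$ for a polynomial $f$ of degree at least $2$. This contradicts Lemma 5.2(ii) and Proposition 2.2. ∎

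Let $\mathcal S^\kappa$ be the set of $\varphi\in C^\infty(M)[1/\mu]$ such that $|\varphi|\le C_{K,\varepsilon}\mu^{\kappa-\varepsilon}$ on $S\cap K$ for every compact $K\subset M$ and every $\varepsilon>0$. We claim that
$$L\mathcal S^\kappa\subset\mathcal S^\kappa,\qquad\bar L\mathcal S^\kappa\subset\mathcal S^\kappa,\qquad T\mathcal S^\kappa\subset\mathcal S^{\kappa-1/2}.\tag{5.5}$$

By the quotient rule it suffices to treat smooth $\varphi$. Lemma 5.3 shows that $\mu^\varepsilon$ is locally Lipschitz along horizontal paths. So $\mu$ stays comparable to $\mu(x)$ along the flow of $X_i$ from $x$ for time $\ell=c\mu(x)^\varepsilon$. Since $\mu\ge0$ is smooth, $\sqrt\mu$ is locally Lipschitz. So the same holds along the flow of the real field $iT/\rho_w$ for time $\ell=c\mu(x)^{1/2}$. Now (5.5) follows by applying the one-variable inequality
$$|\varphi'(0)|\le C_N\Big(\ell^{-1}\sup_{[-\ell,\ell]}|\varphi|+\ell^{N-1}\sup_{[-\ell,\ell]}|\varphi^{(N)}|\Big)$$
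along these flows, with $N$ large.

In particular, $Q_k\in\mathcal S^{1-k}$ for $k=1,2,3$, and $Tg\in\mathcal S^{1/2}$.

### 5.3. An almost conserved quantity

Define
$$\mathfrak a=LQ_3+Q_1Q_3-\tfrac12Q_2^2=g^{-1}(L+\beta)\bar LQ_2-\tfrac12Q_2^2.$$
For a rigid hypersurface this is a classical first integral of Calabi's extremal metric equation [Ca] on a Riemann surface. A priori $\mathfrak a$ lies only in $\mathcal S^{-2}$. The next lemma gains a power of $\mu$.

**Lemma 5.4.** *For each compact $K\subset M$, we have $|X_i\mathfrak a|\le C(|\mathfrak a|+\mu^{-7/4})$ on $S\cap K$ for $i=1,2$.*

*Proof.* By (5.1) and (5.3),
$$\bar L\mathfrak a=gTQ_3\in\mathcal S^{-3/2}.$$

Next we show that $\mathfrak a$ is almost real, up to a phase. By (5.2), $\bar Q_1=\bar Lg/g+2\bar\beta$. Therefore
$$gQ_2-\bar g\bar Q_2=\bar LQ_1-L\bar Q_1=2Tg-2\overline{Tg}\in\mathcal S^{1/2},$$
and so $\bar Q_2-\bar{\mathsf e}Q_2\in\mathcal S^{-1/2}$. Also, by (5.1) and (5.2),
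$$(\bar L+\bar\beta)L(\bar{\mathsf e}Q_2)=\bar{\mathsf e}\,\bar L(L+\beta)Q_2=\bar{\mathsf e}\big[(L+\beta)\bar LQ_2+gTQ_2+(Tg)Q_2\big].$$
Conjugate the second formula for $\mathfrak a$ and use these two facts together with (5.5). This gives $\bar{\mathfrak a}\equiv\bar{\mathsf e}^2\mathfrak a$ modulo $\mathcal S^{-3/2}$. Hence, modulo $\mathcal S^{-3/2}$,
$$L\mathfrak a\equiv L(\mathsf e^2\bar{\mathfrak a})=-2\beta\,\mathsf e^2\bar{\mathfrak a}+\mathsf e^2\,\overline{\bar L\mathfrak a}\equiv-2\beta\mathfrak a.$$
The estimates for $L\mathfrak a$ and $\bar L\mathfrak a$ prove the lemma. ∎

### 5.4. Proof of Proposition 5.1

Suppose that $c:[0,1]\to M$ is horizontal, with $c([0,1))\subset S$ and $\mu(c(1))=0$. We work in a compact neighbourhood of this path. The function
$$\Lambda=1+|Q_1|+|gQ_2|^{1/2}+|g^2Q_3|^{1/3}$$
satisfies
$$\Lambda\le C_\varepsilon\mu^{-\varepsilon}\ \text{ for all }\varepsilon>0,\qquad|X_i\log\mu|\le C\Lambda.\tag{5.6}$$

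**Choice of points.** The function $m(t)=\min_{t'\le t}\log\mu(c(t'))$ is locally Lipschitz on $[0,1)$ and tends to $-\infty$. At almost every $t$, either $m'(t)=0$, or the minimum is attained at $t$ and $|m'(t)|\le C\Lambda(c(t))$. So there are points $y_j=c(t_j)$ with
$$\Lambda(y_j)\to\infty,\qquad\mu_j:=\mu(y_j)\to0,\qquad\mu\ge\mu_j\ \text{ on }c([0,t_j]).$$

Fix $R>0$. We select new points in the manner of Zalcman's lemma [Za], starting at $y=y_j$. If $\Lambda$ reaches $2\Lambda(y)$ along some horizontal path from $y$ of length at most $R/\Lambda(y)$, move $y$ to the first such point on that path, and repeat.

While $\Lambda\le2\Lambda(y)$ along such a path, $\log\mu$ changes by at most $CR$, so the path cannot leave $S$. After $k$ moves we have $\Lambda=2^k\Lambda(y_j)$ and $|\log(\mu/\mu_j)|\le CRk$. The total length travelled is at most $2R/\Lambda(y_j)$. By (5.6),
$$2^k\le C_\varepsilon\mu_j^{-\varepsilon}e^{\varepsilon CRk}\quad\text{for every }\varepsilon>0.$$
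Hence the process stops, at a point $x_j$, after $k=o(\log(1/\mu_j))$ moves.

Put $r_j=1/\Lambda(x_j)\to0$. Let $B_j$ be the set reached from $x_j$ by horizontal paths of length at most $Rr_j$. Then $B_j\subset S$, and on $B_j$ we have $r_j\Lambda\le2$ and $\mu=\mu_j^{1+o(1)}$.

Every point of $B_j$ is joined to $c(0)$ by a horizontal path of bounded length on which $\mu\ge\mu_j^{1+o(1)}$. Lemma 5.4 and Gronwall's inequality give $|\mathfrak a|\le\mu_j^{-7/4-o(1)}$ on $B_j$. Since $|\delta_j|\le\mu_j^{1-o(1)}$, we obtain
$$\sup_{B_j}r_j\Lambda\le2,\qquad r_j\Lambda(x_j)=1,\qquad\sup_{B_j}|\delta_j^2\mathfrak a|\to0.\tag{5.7}$$
By a diagonal choice, we may assume that (5.7) holds with $R=R_j\to\infty$, while still $r_j\to0$ and $\mu(x_j)\to0$.

**Passing to the limit.** By (5.6) and (5.7), the functions $|g_j|$ are locally bounded above and away from zero. By (5.7), the functions
$$q_{k,j}=r_j^k\,g(x_j)^{k-1}\,Q_k\circ s_j\qquad(k=1,2,3)$$
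are therefore locally bounded. By (5.5), the error terms of Lemma 5.2(i) for $g_j$ and $q_{k,j}$ are $O(\mu(x_j)^{1/4})$.

Thus $g_j$ and $q_{k,j}$ have locally bounded $\bar\partial$-derivatives, and so they are locally equicontinuous. A subsequence converges locally uniformly on $\mathbb C$ to functions $G>0$ and $q_1,q_2,q_3$, with $G(0)=1$. By (5.3) and (5.7), in the sense of distributions,
$$G_\zeta=q_1G,\qquad(q_1)_{\bar\zeta}=Gq_2,\qquad(q_2)_{\bar\zeta}=Gq_3,\qquad(q_3)_{\bar\zeta}=0,\tag{5.8}$$
$$(q_3)_\zeta+q_1q_3=\tfrac12q_2^2.\tag{5.9}$$
Elliptic regularity makes all four functions smooth. Moreover,
$$|q_1|+|Gq_2|^{1/2}+|G^2q_3|^{1/3}\ \text{ is at most $2$ on }\mathbb C\text{ and equals $1$ at }0.\tag{5.10}$$

**Identifying the limit.** The function $q_2=G^{-1}(\log G)_{\zeta\bar\zeta}$ is real. By (5.8) and (5.9), $(Gq_3)_\zeta=\frac12Gq_2^2$. Hence
$$\partial_{\bar\zeta}(G|q_3|^2)=\tfrac12Gq_3q_2^2=\partial_{\bar\zeta}(q_2^3/6).$$
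So $G|q_3|^2=(q_2^3-b^3)/6$ for a real constant $b$.

Suppose that the entire function $q_3$ is not identically zero. Off its discrete zero set we have $q_2>b$, and there the positive function
$$H=\int_{q_2}^\infty\frac{6\,dt}{t^3-b^3}$$
satisfies $H_{\bar\zeta}=-1/\bar q_3$. Thus $H$ is a nonconstant positive harmonic function on the complement of a discrete subset of $\mathbb C$. It extends to a positive superharmonic function on $\mathbb C$, and such functions are constant. This is a contradiction.

Therefore $q_3\equiv0$, and (5.9) gives $q_2\equiv0$. Then $q_1$ is entire, and by (5.10) it is a constant of modulus $1$. It follows that $G=|e^{q_1\zeta}|^2$.

By Lemma 5.2(ii) and a rotation of $\zeta$, the domain $X_{\exp}$ is a limit of $\Omega$. This contradicts Proposition 2.2. ∎

### 5.5. Proof of Theorem A

The Bergman metric of the ball is Einstein. Conversely, let $\Omega\Subset\mathbb C^2$ be smooth and pseudoconvex, with Einstein Bergman metric. A boundary point farthest from the origin is strongly pseudoconvex, so (Q1) applies.

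Suppose that the compact set of weakly pseudoconvex boundary points is nonempty, and let $x_0$ maximize $|Z|^2$ on it. After a unitary change of coordinates, $\rho_w(x_0)\ne0$.

By Proposition 5.1, the integral curves of $X_1$ and $X_2$ through $x_0$ consist, near $x_0$, of weakly pseudoconvex points. Hence $(X_1^2+X_2^2)|Z|^2\le0$ at $x_0$. On the other hand, $g(x_0)=0$, so at $x_0$
$$(X_1^2+X_2^2)|Z|^2=4\operatorname{Re}L\bar L|Z|^2=4\operatorname{Re}(1+|p|^2+\bar gw)>0.$$
This contradiction shows that $\Omega$ is strongly pseudoconvex. By (Q2), it is biholomorphic to the ball. ∎
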